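# Rigidity of the arithmetic degrees, of jump ideals, and of the hyperdegrees below Kleene's $\mathcal O$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the arithmetic degrees have no nontrivial automorphism and are biinterpretable with second-order arithmetic. The proof is local. In both the arithmetic and the Turing degrees, every jump ideal is rigid and biinterpretable with its own $\omega$-model, and distinct cones are never isomorphic. We also prove that the hyperdegrees below Kleene's $\mathcal O$ are rigid and biinterpretable with the $\omega$-model of sets hyperarithmetic in $\mathcal O$.

## 1. Introduction

Let $\mathcal D_T$, $\mathcal D_{\rm a}$ and $\mathcal D_h$ be the partial orders of Turing, arithmetic and hyperarithmetic degrees. Barnes [Ba], building on Kjos-Hanssen and Shore [KS], decided the $\Sigma_2$ theory of $\mathcal D_h(\le\mathcal O)$. Behind such results lies the question of how much a degree ordering, global or local, knows about the sets in its degrees. The strongest possible answer is rigidity together with biinterpretability.

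An *ideal* is a nonempty, downward closed set of degrees that is closed under joins. A *jump ideal* is an ideal of $\mathcal D_T$ closed under $X\mapsto X'$, or an ideal of $\mathcal D_{\rm a}$ closed under $X\mapsto X^{(\omega)}$. For an ideal $I$, let $\mathcal S_I$ be the family of sets whose degrees lie in $I$, and put
$$\mathcal M_I=(\omega,\mathcal S_I;+,\times,\in),\qquad I_{\ge\mathbf p}=\{\mathbf x\in I:\mathbf x\ge\mathbf p\}.$$
We call $I$ *biinterpretable* with $\mathcal M_I$ if the following hold without parameters: the reducibility is definable in $\mathcal M_I$; the order $(I,\le)$ interprets $\mathcal M_I$; and the map sending an interpreted set to its degree is definable in $(I,\le)$.

### Previous results

- Slaman and Woodin proved rigidity and biinterpretability for $\mathcal D_h$. Shore [Sh2] extended this to ideals closed under the hyperjump. These do not include $\mathcal D_h(\le\mathcal O)$.
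- Slaman and Woodin [SW2] proved that every automorphism of $\mathcal D_T$ is induced by an arithmetic function. Using this, OpenAI [OA] proved in 2026 that $\mathcal D_T$ is rigid, and hence biinterpretable with second-order arithmetic. Kjos-Hanssen [KH] adapted the argument to Baire measurable automorphisms of the truth-table degrees.
- For Turing jump ideals containing $\mathbf 0^{(\omega)}$, Shore [Sh3] proved that automorphisms fix the degrees above $\mathbf 0''$, and characterized the definable relations that are invariant under the double jump.
- Shore [Sh1] refuted the conjecture that all Turing cones are isomorphic. Coding methods, as in [NSS], recover the base of a cone only up to finitely many jumps.
- For $\mathcal D_{\rm a}$, coding methods as in [NS] likewise lose a jump. To my knowledge, its rigidity has remained open.

### New results

**Theorem A.** *Let $I,J$ be jump ideals, both in $\mathcal D_{\rm a}$ or both in $\mathcal D_T$, and let $\mathbf p\in I$, $\mathbf q\in J$. Every order isomorphism $I_{\ge\mathbf p}\to J_{\ge\mathbf q}$ is the identity. In particular:*

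1. *The arithmetic degrees are rigid.*
2. *Every jump ideal of $\mathcal D_{\rm a}$ or $\mathcal D_T$ is rigid.*
3. *In either structure, distinct cones are not isomorphic.*

**Theorem B.** *If an ideal $I$ of $\mathcal D_h$ contains the degree of $\mathcal O$, then every isomorphism of $I$ onto an ideal of $\mathcal D_h$ is the identity.*

**Theorem C.** *Let $I$ be $\mathcal D_h(\le\mathcal O)$, or a jump ideal of $\mathcal D_{\rm a}$ or $\mathcal D_T$. Then $I$ is biinterpretable with $\mathcal M_I$.*

So a relation on such an $I$ is definable exactly when its pullback to sets is definable in $\mathcal M_I$, and the two theories are computably isomorphic. This determines the full theory and the definable relations of Barnes's structure.

### Method

The proof in [OA] does not give Theorem A, for two reasons. It iterates fixed reductions unboundedly often, which for arithmetic reductions costs unboundedly many jumps. It also starts from a Borel representation of an automorphism of the whole of $\mathcal D_T$.

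We use no representation theorem. For an isomorphism $\pi$, the argument has three steps.

1. The image of a Cohen generic degree bounds a Cohen generic $a$. This uses the connectedness of $\mathbb R$.
2. This $a$ satisfies $\pi(\deg a)\le\deg a$.
3. One sufficiently generic $a$ with that property forces $\mathbf x\le\pi(\mathbf x)$.

The idea of applying Baire category to real addition comes from [OA], as does the recurrence in the Turing case of Lemma 4.2. Section 3 adapts Shore's effective successor coding [Sh2]. Lemmas 2.1 and 6.1 adapt Slaman–Woodin coding [SW1]. The interleaving of three unbounded functions in Lemma 4.1 is in the spirit of the oscillation coding of Veličković and Woodin [VW].

## 2. Preliminaries

Let $r\in\{T,{\rm a},h\}$. Degrees are $r$-degrees, and $\mathbf x$ usually denotes the degree of $X$. Put
$$Z^*=Z'',\qquad Z^*=Z^{(\omega)},\qquad Z^*=\mathcal O^Z$$
in the three cases respectively, and write $Z^{*n}$ for the $n$th iterate. If $Y\le_r Z$, then $Y^*\le_T Z^*$. Also, $Z^*$ computes a list of all sets $\le_r Z$. Every degree contains an *introreducible* set, meaning an infinite set computable from each of its infinite subsets: take the set of initial segments of any representative.

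"Almost all" and "a.e." refer to Baire category. A real number is identified with its rational cut. An element of $2^\omega$ is also read as a binary real, which changes neither degrees nor meagerness. We freely use the Kuratowski–Ulam theorem and the continuity of Borel maps on comeager sets.

Call $G$ *generic over $Z$* if it meets every dense set of strings computable from $Z^*$. Almost all $G$ are generic over $Z$, and some such $G$ is arithmetic in $Z^*$. Genericity is preserved by computable homeomorphisms and by passing to a computable family of columns. We use the following standard facts about $G$ generic over $Z$; see [Fe], [Sa, IV.3] and [GM].

**(G1)** Let $Y\le_r Z$. Then $G$ is 2-generic relative to $Y$. If $W\le_r Y\oplus G$, then $W\le_T Y_1\oplus G$ for some $Y_1\equiv_r Y$. If $r=h$, then $\omega_1^{Z\oplus G}=\omega_1^Z$.

By (G1), the next two facts reduce to their familiar Turing versions.

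**(G2)** If $W,Y\le_r Z$ and $W\le_r Y\oplus G$, then $W\le_r Y$.

**(G3)** If $G=G_0\oplus G_1\oplus G_2$, then $G_1\not\le_r Z\oplus G_0$ and
$$(\mathbf z\vee\mathbf g_0\vee\mathbf g_1)\wedge(\mathbf z\vee\mathbf g_0\vee\mathbf g_2)=\mathbf z\vee\mathbf g_0.$$
The same holds with $G_0$ omitted throughout.

We also use Spector's theorem [Sa, II.7]: $\mathcal O\not\le_h X$ if and only if $\omega_1^X=\omega_1^{CK}$, and in that case $\mathcal O^X\le_h X\oplus\mathcal O$.

**Lemma 2.1.** *Let $\Phi$ be a Turing functional such that $\Phi(Y\oplus G)$ is total for a dense set of $G\in[\sigma]$. Call $j\ge|\sigma|$ sensitive if two equally long extensions of $\sigma$ that differ only at $j$ give incompatible outputs. The set of sensitive positions is c.e. in $Y$. If it is finite, then every total $\Phi(Y\oplus G)$ with $G\in[\sigma]$ is computable from $Y$.*

*Proof.* The first claim is clear. For the second, take $\sigma'\subset G$ extending $\sigma$ beyond all sensitive positions. Suppose two equally long extensions of $\sigma'$ give different outputs at $n$. Connect them by a sequence of single-bit changes. By density, there is a common suffix that makes all the intermediate strings converge at $n$. Two adjacent strings then disagree, giving a new sensitive position, which is impossible. So $Y$ computes the output by searching for any convergent extension of $\sigma'$. ∎

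## 3. Coding sets, and the proof of Theorem B

For a tuple of degrees $\bar{\mathbf t}=(\mathbf d,\mathbf e_0,\mathbf e_1,\mathbf f_0,\mathbf f_1,\mathbf k,\mathbf l,\mathbf m)$, let $\operatorname{Set}(\bar{\mathbf t})$ consist of those $n$ for which there are degrees $\mathbf u_0,\dots,\mathbf u_n$ with
$$\mathbf u_0\le\mathbf d,\qquad \mathbf u_i\le\mathbf f_i\ \ (i\le n),\qquad \mathbf u_{i+1}\le\mathbf u_i\vee\mathbf e_i\ \ (i<n),$$
$$\mathbf u_n\le\mathbf k,\qquad \mathbf m\le\mathbf u_n\vee\mathbf l.$$
Subscripts of $\mathbf e$ and $\mathbf f$ are read modulo 2. The tuple *codes* $X$ if
$$\operatorname{Set}(\bar{\mathbf t})=\hat X:=\{2n+X(n):n\in\omega\}.$$

If the tuple lies in $I_{\ge\mathbf p}$, we can replace each witness $\mathbf u_i$ by $\mathbf u_i\vee\mathbf p\in I_{\ge\mathbf p}$. Order isomorphisms $I_{\ge\mathbf p}\to J_{\ge\mathbf q}$ preserve joins, so **they preserve the set coded by a tuple**.

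**Lemma 3.1.**

1. *If a tuple below $\mathbf z$ codes $X$, then $X\le_T Z^*$. If $r=h$, then in fact $X\le_h Z$.*
2. *If $G$ is generic over $P$, then every set $X$ is coded by a tuple in $[\mathbf p,\mathbf p\vee\mathbf g\vee\mathbf x]$.*

*Proof.* (1) For $r=T$, the set $\hat X$ is $\Sigma^0_3(Z)$. For $r={\rm a}$, once indices for the witnesses and reductions are given, their correctness is an arithmetic sentence about $Z$. In both cases $\hat X$ is c.e. in $Z^*$. For $r=h$, it is $\Pi^1_1(Z)$, because $\le_h$ is $\Pi^1_1$ and $\Pi^1_1$ is closed under the quantifier $\exists U\le_h Z$. The claim follows because $\hat X$ contains exactly one of $2n$ and $2n+1$.

(2) Split $G$ into columns $M,G_0,G_1,\dots$. Put $D=G_0$ and
$$E_i=\bigoplus_n(G_{2n+i}\triangle G_{2n+i+1}),\qquad F_i=\bigoplus_nG_{2n+i}\qquad(i<2),$$
$$K=\bigoplus_nG_{2n+X(n)},\qquad L=\bigoplus_n(G_n\triangle M).$$
The tuple consists of the degrees of $D,E_0,E_1,F_0,F_1,K,L,M$, each joined with $P$.

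We first show that $K\oplus G_m$ is generic over $P$ whenever $m\notin\hat X$. Fix $m$, a dense set $\mathcal A\le_T P^*$, and a finite assignment to $G$. Choose $N$ so that $m<2N$ and the assignment mentions no $G_j$ with $j\ge2N$. Run through the finitely many possibilities for $X{\restriction}N$ with $m\notin\hat X$. For each, extend the induced assignment to $K\oplus G_m$ so that it meets $\mathcal A$. Copy new bits of column $n$ of $K$ to $G_{2n+X(n)}$ if $n<N$, and to both $G_{2n}$ and $G_{2n+1}$ otherwise. The resulting assignment works for every $X$ with $m\notin\hat X$. Such assignments form a dense $P^*$-computable set, so $G$ meets it.

For $i<2$, the set $E_i\oplus F_{1-i}$ is generic over $P$. With subscripts of $E$ and $F$ read modulo 2, we have $G_n\oplus E_n\equiv_T G_{n+1}\oplus E_n$, and $G_{n+1}$ is a column of $F_{n+1}$. By (G3),
$$(\mathbf p\vee\mathbf g_n\vee\mathbf e_n)\wedge\mathbf f_{n+1}=\mathbf p\vee\mathbf g_{n+1}.$$
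So any witnesses satisfy $\mathbf u_i\le\mathbf p\vee\mathbf g_i$, by induction.

If $n\in\hat X$, the degrees $\mathbf u_i=\mathbf p\vee\mathbf g_i$ are witnesses. If $n\notin\hat X$, witnesses would satisfy $\mathbf u_n\le(\mathbf p\vee\mathbf g_n)\wedge\mathbf k=\mathbf p$, and hence $M\le_r P\oplus L$. This is impossible, since $L\oplus M$ is generic over $P$. ∎

**Proof of Theorem B.** Let $\pi:I\to J$ be an isomorphism and let $\mathbf x\in I$. We show that $\mathbf x\le\pi(\mathbf x)$.

If $X\ge_h\mathcal O$, then $\mathbf x$ bounds a generic over $\emptyset$. So $X$ is coded below $\mathbf x$, hence below $\pi(\mathbf x)$, and Lemma 3.1(1) applies.

Otherwise $\mathcal O^X\in\mathcal S_I$ by Spector's theorem, so some $G_0\oplus G_1\in\mathcal S_I$ is generic over $X$. Lemma 3.1 gives $\mathbf x\le\pi(\mathbf x\vee\mathbf g_i)$ for $i=0,1$. By (G3), the meet of these two degrees is $\pi(\mathbf x)$.

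In particular $\mathcal O\in\mathcal S_J$. The same argument therefore applies to $\pi^{-1}$ and gives $\pi(\mathbf x)\le\mathbf x$. ∎

## 4. Category lemmas

In this section and the next, $r\in\{T,{\rm a}\}$. An *$r$-functional* is a map $Z\mapsto\Phi_e(Z^{(k)})$ with $e,k$ fixed, where $k=0$ if $r=T$. No isomorphism appears in this section.

Fix a set $C$, and define
$$A\approx B\iff A\le_T(B\oplus C)^*\ \text{ and }\ B\le_T(A\oplus C)^*.$$
There is a countable family of Borel maps such that $A\approx B$ implies $A=f(B)$ and $B=f'(A)$ for two of its members. There are also only countably many $r$-functionals. So if nonmeager many points have witnesses related to them by $\approx$ and $\le_r$, then almost all points of some basic open set have witnesses given by the same maps and functionals. We call this step *fixing the indices*.

A Borel map $\theta:2^\omega\to2^\omega$ is *category preserving on $[\sigma]$* if
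$$\forall\tau\supseteq\sigma\ \ \exists\eta\ \ \forall\eta'\supseteq\eta\quad [\tau]\cap\theta^{-1}[\eta']\text{ is nonmeager}.\tag{†}$$
Then preimages of meager sets are meager in $[\sigma]$. Indeed, if the preimage of a closed nowhere dense set were comeager in $[\tau]$, we could choose $[\eta']$ disjoint from that set and contradict (†). Condition (†) passes to smaller cylinders. It also passes to finite products of maps, with boxes in place of cylinders.

Let $\theta_e(u)=\Phi_e((u\oplus C)^{*2})$ if this is a set, and let $\theta_e(u)=\emptyset$ otherwise. Write $a\lhd u$ if $a=\theta_e(u)$ for some $e$ such that $\theta_e$ is category preserving on a cylinder containing $u$. For every meager set $\mathcal N$, almost all $u$ have no $a\lhd u$ in $\mathcal N$.

### Extracting a generic

**Lemma 4.1.** *Split $u$ into six columns $x_i,y_i$ $(i<3)$, read as reals. Almost all $u$ have the following property. Whenever*
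$$A_i\approx x_i,\qquad B_i\approx y_i,\qquad D_i\approx x_i+y_i,\qquad D_i\le_r A_i\oplus B_i\qquad(i<3),$$
*there is $a\lhd u$ with $a\le_r\bigoplus_{i<3}(A_i\oplus B_i)$.*

*Proof.* Suppose not, and fix the indices of counterexamples on a cylinder $[\sigma]$. Consider one value of $i$ and drop the subscript. We obtain open intervals $U,V$, Borel maps $f,g,h$ and an $r$-functional $\Phi$ such that $A=f(x)$, $B=g(y)$ and
$$h(x+y)=\Phi(f(x)\oplus g(y))$$
for almost all $(x,y)\in U\times V$. A fixed Borel map recovers $x+y$ from $h(x+y)$, so $h$ is injective on a comeager subset of $U+V$.

*Step 1: an unbounded function.* Write $\Phi(Z)=\Phi_e(Z^{(k)})$. When this is total, let $\nu_Z$ be the least strictly increasing function such that $\nu_Z(n)$ bounds the running time and use of

- the computation $\Phi_e(Z^{(k)})(n)$, and
- each computation $\Phi_n(Z^{(j)})(n)$ with $j<k$ that halts.

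Then $\nu_Z\le_r Z$. For each $\beta\in\omega^\omega$, the map $\Phi$ is uniformly continuous on $\{Z:\nu_Z\le\beta\text{ pointwise}\}$. This is because, on that set, bit $n$ of each successive jump, and of the output, is determined by the first $\beta(n)$ bits of the preceding oracle.

Put $\nu(x,y)=\nu_{f(x)\oplus g(y)}$. We claim that $\{(x,y):\nu(x,y)\le\beta\}$ is meager for every $\beta$. Otherwise, shrink the intervals so that this set is comeager in $U\times V$ and $U$ is shorter than $V$.

Fix $n$. There is $m$ such that, almost everywhere, $h(x+y)(n)$ is determined by $f(x){\restriction}m$ and $g(y){\restriction}m$. Choose an open interval $U'\subseteq U$ on which $f(x){\restriction}m$ is a.e. constant. For almost all $y\in V$, the bit $h(\cdot)(n)$ is then a.e. constant on $U'+y$. These intervals cover the connected set $U'+V$, so the bit is a.e. constant on $U'+V$.

Now $U'+V$ contains the nonempty interval $(\sup U+\inf V,\ \inf U+\sup V)$, which does not depend on $n$. So $h$ is a.e. constant on that interval. This contradicts injectivity and proves the claim.

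*Step 2: interleaving.* We now have three maps $\nu_i(x_i,y_i)$. Restrict each to a comeager set on which it is defined and continuous.

Define the *record* of three increasing sequences, finite or infinite, as follows. List the union of their ranges in increasing order, and colour each number by the least $i$ whose sequence contains it. At each change of colour, write 0 if the colour increases by 1 modulo 3, and write 1 otherwise. Let $\theta(u)$ be the record of $\nu_0,\nu_1,\nu_2$, padded with zeros if it is finite. Then $\theta(u)\le_r\bigoplus_i(A_i\oplus B_i)$.

We verify (†) for $\theta$. Call a relatively open subset $O$ of the domain of $\nu_i$ *ready with stem $s$* if $\nu_i$ extends $s$ throughout $O$ and its next value is unbounded on $O$. Every nonempty relatively open set contains a ready one. To see this, take the least unbounded coordinate, which exists by Step 1. There are only finitely many possibilities for the earlier coordinates, and one of them works.

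Given $\tau\supseteq\sigma$, choose ready sets $O_i$ whose product lies in $[\tau]$, with stems not all empty. Let $\eta$ be the record of the stems. For any $i$, we can shrink $O_i$ to a ready set whose stem properly extends the old one by numbers larger than everything in the three current stems. Choosing $i$ appropriately appends either desired bit to the record. So we can reach any $\eta'\supseteq\eta$. Finally, shrink each $O_i$ so that the next value of $\nu_i$ exceeds everything in the stems. On the resulting nonmeager product, $\theta$ extends $\eta'$. This proves (†).

We have $\theta(u)\le_T(u\oplus C)^{*2}$ almost everywhere in $[\sigma]$. So $\theta$ agrees a.e. with one $\theta_e$ on a smaller cylinder. For almost all $u$ in that cylinder, $\theta(u)\lhd u$. This contradicts the choice of counterexamples. ∎

### Recovering ratios

Let $U,V,W$ be bounded open intervals. Let $f_1,f_2,f_3,h$ be Borel maps into $2^\omega$, defined on $U$, $V$, $W$ and $U+V+W$ respectively, with $f_3$ and $h$ injective on comeager sets. Suppose that $\Phi,\Psi$ are $r$-functionals and that, for almost all $(a,b,c)\in U\times V\times W$,
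$$
\begin{aligned}
h(a+b+c)&=\Phi(f_1(a),f_2(b),f_3(c)),\\
f_3(c)&=\Psi(f_1(a),f_2(b),h(a+b+c)).
\end{aligned}\tag{1}
$$

Choose comeager sets $\mathcal H\subseteq U+V+W$ and $\mathcal F\subseteq W$ on which $h$ and $f_3$, respectively, are continuous and injective. Choose a comeager set $\mathcal E$ of triples that satisfy (1), $a+b+c\in\mathcal H$ and $c\in\mathcal F$.

Sequences $(a_i),(b_j),(c_l)$ in $U,V,W$ are *in general position* if, for all $i,j,l$ and every rational linear combination $\xi$ of the $a$'s:

- $(a_i,b_j,c_l+\xi)\in\mathcal E$ whenever $c_l+\xi\in W$;
- $\xi+b_j+c_l\in\mathcal H$ whenever this number lies in $U+V+W$.

These are countably many conditions. Each involves finitely many terms and fails only for a meager set of values of those terms.

**Lemma 4.2.** *Suppose the sequences are in general position and are dense in open subintervals $U',V',W'$ of $U,V,W$. Put*
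$$R=\bigoplus_i\big(f_1(a_i)\oplus f_2(b_i)\oplus f_3(c_i)\big).$$
*There is $\varepsilon>0$ such that, whenever $a<a'<a''$ are terms of $(a_i)$ in $U'$ with $a''-a<\varepsilon$, the ratio $t=(a'-a)/(a''-a)$ satisfies $t\le_r R$.*

*Proof for $r={\rm a}$.* We avoid iterating (1) by using approximate arithmetic progressions. Let $S=\{a_i+b_j:i,j\in\omega\}$. For $s,s'\in S$ define
$$s\sim_m s'\iff h(s+c_l){\restriction}m=h(s'+c_l){\restriction}m\ \text{ for all }l<m.$$
By (1), this relation on $m$ and the indices of $s,s'$ is computable from one finite jump of $R$. It has two further properties.

**(i)** The numbers $\delta_m=\sup\{|s-s'|:s\sim_m s'\}$ tend to 0.

Otherwise, along a subsequence, there are $s_m\sim_m s'_m$ converging to distinct points $p,p'$ in the closure of $U+V$. Choose $c\in W'$ with $p+c,\,p'+c\in\mathcal H$. Some bit of $h$ takes different constant values on $\mathcal H$ near these two points. Fix $c_l$ sufficiently close to $c$. Then $h(s_m+c_l)$ and $h(s'_m+c_l)$ differ at that bit for all large $m$ in the subsequence, a contradiction.

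**(ii)** Let $p=\xi+b_j$, where $\xi$ is a rational convex combination of the $a$'s. For each $m$, all points of $S$ sufficiently close to $p$ are $\sim_m$-equivalent.

This holds because every $p+c_l$ lies in $\mathcal H$.

Fix a term $b\in V'$ of $(b_j)$. For $n\ge1$, an *$(n,m)$-chain* is a sequence $x_0=a,x_1,\dots,x_n=a''$ of terms of $(a_i)$ such that, for some term $b'$ of $(b_j)$,
$$x_{j+1}+b\ \sim_m\ x_j+b'\qquad(j<n).$$
Put $p_j=a+(j/n)(a''-a)$. Each difference $x_{j+1}-x_j$ is within $\delta_m$ of $b'-b$, so $|x_j-p_j|\le2n\delta_m$.

Call a triple $(k,i,n)$ with $i\le n$ *accepted* if, for every $m$, some $(n,m)$-chain satisfies $x_i+b\sim_k a'+b$. Acceptance is arithmetic in $R$. For an accepted triple, letting $m\to\infty$ gives $|p_i-a'|\le\delta_k$. That is,
$$|i/n-t|\le\delta_k/(a''-a).\tag{2}$$

For each $k$, some triple $(k,i,n)$ is accepted. Choose $n$ large and $i\le n$ so that $b+(a''-a)/n\in V'$ and $p_i+b$ lies in an open neighbourhood of $a'+b$ given by (ii) for $\sim_k$. Given $m$, choose the interior terms $x_j$ very close to $p_j$, and choose $b'$ very close to $b+(a''-a)/n$. Both $x_{j+1}+b$ and $x_j+b'$ are then close to $p_{j+1}+b$. By (ii), we obtain the required chain.

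Take the first accepted triple for each $k$. By (i) and (2), this gives a sequence of rationals, arithmetic in $R$, that converges to $t$. So $t\le_{\rm a}R$.

*Proof for $r=T$, following [OA].* By continuity and injectivity, there are a bit $n$ and disjoint closed intervals $L_0<L_1$ in $W'$, of equal length $\varepsilon>0$, such that $f_3(\cdot)(n)$ takes different constant values on $L_0\cap\mathcal F$ and $L_1\cap\mathcal F$. Let $L$ be the convex hull of $L_0\cup L_1$, and let $z_0\in L$ be a term of $(c_l)$.

If $f_3(z_k)(n)$ has the value taken on $L_0$, put $z_{k+1}=z_k+a'-a$. Otherwise put $z_{k+1}=z_k+a'-a''$. The steps are shorter than $\varepsilon$, no right step starts in $L_1$, and no left step starts in $L_0$. By induction and general position, every $z_k$ lies in $L\cap\mathcal F$.

If $z_{k+1}=z_k+a'-x$, where $x\in\{a,a''\}$, then (1) gives
$$f_3(z_{k+1})=\Psi\big(f_1(x),f_2(b_0),\Phi(f_1(a'),f_2(b_0),f_3(z_k))\big).$$
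So $R$ computes the sequence of directions of the steps. If $j$ of the first $k$ steps go left, then $z_k-z_0=(a''-a)(kt-j)$. Hence $|t-j/k|\le|W|/(k(a''-a))$, and $t\le_T R$. ∎

### Recovering the generic itself

Ratios determine points only up to an affine map. To remove this ambiguity we use the cubic
$$\varphi(x)=3x^2-2x^3.$$
It is an increasing homeomorphism of $[0,1]$, and its critical points are 0 and 1.

**Lemma 4.3.** *Fix a set $P$. Almost all $(u,v,w)$ have the following property. Suppose that $a\lhd u$, $b\lhd v$, $c\lhd w$, and that*
$$A_1\approx a,\qquad A_2\approx b,\qquad A_3\approx c,$$
$$P\le_r A_1\le_r u\oplus P,\qquad A_2\le_r v\oplus P,\qquad A_3\le_r w\oplus P.$$
*Suppose also that for each $\chi\in\{\mathrm{id},\varphi\}$ there is $D_\chi\approx\chi(a)+b+c$ with*
$$D_\chi\le_r A_1\oplus A_2\oplus A_3,\qquad A_3\le_r A_1\oplus A_2\oplus D_\chi.$$
*Then $a\le_r A_1$.*

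*Proof.* Suppose not, and fix the indices of counterexamples on a box $[\sigma_1]\times[\sigma_2]\times[\sigma_3]$. Thus $a=\alpha(u)$, $b=\beta(v)$ and $c=\gamma(w)$, where $\alpha,\beta,\gamma$ are category preserving on the respective cylinders. Also
$$A_1=f_1(a),\qquad A_2=f_2(b),\qquad A_3=f_3(c),\qquad D_\chi=h_\chi(\chi(a)+b+c).$$
Fixed Borel maps invert these maps on the values that occur, and fixed $r$-functionals give all the reductions.

By (†), choose open intervals $U,V,W\subseteq(0,1)$ all of whose subintervals have nonmeager preimages in the respective cylinders. A Borel statement about $(a,b,c)$ that holds for almost all $(u,v,w)$ in the box then holds a.e. in $U\times V\times W$. Otherwise it would fail a.e. in a sub-box, and hence for nonmeager many $(u,v,w)$.

We are therefore in the setting of Lemma 4.2 twice: with $(U,f_1,h_{\rm id})$, and with $(\varphi(U),f_1\circ\varphi^{-1},h_\varphi)$.

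Extend the $\sigma_i$ so that $\alpha,\beta,\gamma$ take values in $U,V,W$ almost everywhere. Apply (†) to the new strings to obtain subintervals $U',V',W'$. For sequences $(u_i),(v_i),(w_i)$ from the new cylinders, put $a_i=\alpha(u_i)$, $b_i=\beta(v_i)$ and $c_i=\gamma(w_i)$. Almost all choices of sequences have these properties:

- $(a_i),(b_i),(c_i)$ are dense in $U',V',W'$.
- They are in general position for the first setting, and $(\varphi(a_i)),(b_i),(c_i)$ are in general position for the second.
- The fixed functionals compute $f_1(a_i),f_2(b_i),f_3(c_i)$ from $u_i\oplus P$, $v_i\oplus P$, $w_i\oplus P$, respectively.
- $P\le_r f_1(a_0)$ and $a_0\not\le_r f_1(a_0)$.

Let $G$ be the join of all the $u_i,v_i,w_i$ except $u_0$, with their fixed prefixes removed. By Kuratowski–Ulam, we can fix $u_0$ with $a_0\in U'$ so that the listed properties hold for almost all $G$. Choose such a $G$ that is generic over $a_0\oplus f_1(a_0)$. The two settings have the same oracle $R$, and
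$$R\le_r f_1(a_0)\oplus G.$$

Choose terms $a',a'',a_0+\lambda$ of $(a_i)$ in $U'$ with $a_0<a'<a''<a_0+\lambda$ and $\lambda$ sufficiently small. Consider the cubic
$$F(t)=\frac{\varphi(a_0+\lambda t)-\varphi(a_0)}{\varphi(a_0+\lambda)-\varphi(a_0)}.$$
By Lemma 4.2 in the first setting, $t'=(a'-a_0)/\lambda$ and $t''=(a''-a_0)/\lambda$ are $\le_r R$. By Lemma 4.2 in the second, so are $F(t')$ and $F(t'')$. Also $F(0)=0$ and $F(1)=1$.

The reals $\le_r R$ form a real closed field. By interpolation it contains the coefficients of $F$, and hence the critical points $t_-=-a_0/\lambda$ and $t_+=(1-a_0)/\lambda$ of $F$. Therefore
$$a_0=\frac{-t_-}{t_+-t_-}\ \le_r\ f_1(a_0)\oplus G.$$
By (G2), $a_0\le_r f_1(a_0)$, a contradiction. ∎

### Recovering an arbitrary set

**Lemma 4.4.** *Let $X$ be introreducible, with $X\not\le_r Y$. For almost all $a\in2^\omega$, there is no $D\approx a\cap X$ with $D\le_r Y\oplus a$.*

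*Proof.* Suppose otherwise. Use (G1) and fix the indices. We obtain $Y_1\equiv_r Y$, a Turing functional $\Phi$, Borel maps $h,h'$ and a string $\sigma$ such that, for almost all $a\in[\sigma]$,
$$\Phi(Y_1\oplus a)=h(a\cap X),\qquad h'(h(a\cap X))=a\cap X.$$

Every sensitive position, in the sense of Lemma 2.1, belongs to $X$. Indeed, let $\tau,\tau'\supseteq\sigma$ be equally long and differ only at $j\notin X$. For almost all tails $z$, both $\tau^\frown z$ and $\tau'^\frown z$ satisfy the identities. They have the same intersection with $X$, so $\tau$ and $\tau'$ give compatible outputs.

If there are infinitely many sensitive positions, then $Y_1$ computes an infinite subset of $X$, and hence computes $X$. This contradicts the hypothesis.

If there are finitely many, Lemma 2.1 shows that $h(a\cap X)$ takes only countably many values on a comeager subset of $[\sigma]$. The same then holds for $a\cap X$. This is impossible: since $X$ is infinite, each set $\{a:a\cap X=B\}$ is nowhere dense. ∎

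## 5. Proof of Theorem A

We must find points of the preceding comeager sets inside a given ideal. Call a relation on sets and numbers *tame* if a fixed oracle machine decides it from $Z^{*k}$, where $Z$ is the join of its set arguments and $k$ is fixed. These are the lightface Borel relations of rank below $\omega$ for $r=T$, and of rank below $\omega^2$ for $r={\rm a}$.

Tame relations include $\le_r$. They are closed under connectives, number quantifiers, and quantifiers over sets computable from a fixed iterate $Z^{*k}$. The definability of Cohen forcing gives two further standard facts; see [Ke] and [Sa, IV.3].

- Tame relations are closed under the quantifier "for nonmeager many $u$".
- For each tame relation $\mathcal R(Z,u)$ there is $N$ such that, whenever $\{u:\mathcal R(Z,u)\}$ is comeager, it has a member computable from $Z^{*N}$.

In particular $\approx$, $\lhd$, and the properties stated in Lemmas 4.1, 4.3 and 4.4 are tame in their displayed variables and $C$.

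**Proposition 5.1.** *There is a number $N$, depending only on $r$, with the following property. Let $I,J$ be ideals, let $\pi:I_{\ge\mathbf p}\to J_{\ge\mathbf q}$ be an isomorphism, and let $\mathbf x\in I_{\ge\mathbf p}$. Let $G\in\mathcal S_I$ be generic over $P$, and let $H\in\mathcal S_J$ be generic over $Q$. Suppose that*
$$\deg C\ \ge\ \mathbf x\vee\pi(\mathbf x)\vee\pi(\mathbf p\vee\mathbf g)\vee\pi^{-1}(\mathbf q\vee\mathbf h)$$
*and $C^{*N}\in\mathcal S_I$. Then $\mathbf x\le\pi(\mathbf x)$.*

*Proof.* For $Z\in\mathcal S_I$ put $\pi[Z]=\pi(\deg(Z\oplus P))$. For $Z\in\mathcal S_J$ put $\rho[Z]=\pi^{-1}(\deg(Z\oplus Q))$. Both operations preserve reducibility and joins. We claim that
$$A\in\pi[Z]\ \text{ or }\ A\in\rho[Z]\quad\Longrightarrow\quad A\approx Z.\tag{3}$$
Suppose $A\in\pi[Z]$. Lemma 3.1(2) codes $Z$ in $[\mathbf p,\mathbf p\vee\mathbf g\vee\mathbf z]$. The image of this code lies below $\deg(A\oplus C)$, so $Z\le_T(A\oplus C)^*$. Similarly, $A$ is coded in $[\mathbf q,\mathbf q\vee\mathbf h\vee\deg A]$. The preimage of that code lies below $\deg(Z\oplus C)$, so $A\le_T(Z\oplus C)^*$. The case of $\rho$ is symmetric.

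Take an introreducible $X\in\mathbf x$ and a set $Y\in\pi(\mathbf x)$, and suppose $X\not\le_r Y$. Consider the triples $(u,v,w)$ such that:

- each of $u,v,w$ has the property in Lemma 4.1;
- $(u,v,w)$ has the property in Lemma 4.3;
- every $a\lhd u$ has the property in Lemma 4.4.

They form a comeager set. It is defined from $C,P,X,Y$ by a single tame relation that does not depend on $\pi$. Since $P,X,Y\le_r C$, some such triple is computable from $C^{*N}$, for an $N$ depending only on $r$. Fix this triple. Its entries lie in $\mathcal S_I$.

Let $x_i,y_i$ be the columns of $u$. By (3), representatives of $\pi[x_i]$, $\pi[y_i]$ and $\pi[x_i+y_i]$ satisfy the hypotheses of Lemma 4.1. So there is $a\lhd u$ with $\deg a\le\pi[u]$. In the same way we obtain $b\lhd v$ and $c\lhd w$ with $\deg b\le\pi[v]$ and $\deg c\le\pi[w]$. In particular $a,b,c\in\mathcal S_J$.

Choose
$$A_1\in\rho[a],\qquad A_2\in\rho[b],\qquad A_3\in\rho[c],\qquad D_\chi\in\rho[\chi(a)+b+c].$$
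Applying $\pi^{-1}$ gives $P\le_r A_1\le_r u\oplus P$, and likewise $A_2\le_r v\oplus P$ and $A_3\le_r w\oplus P$. Given $a$ and $b$, the reals $c$ and $\chi(a)+b+c$ compute each other. Together with (3), this verifies all hypotheses of Lemma 4.3. Hence $a\le_r A_1$.

It follows that $a\in\mathcal S_I$ and $\deg(a\oplus P)\le\rho[a]$. Applying $\pi$ gives
$$\pi[a]\le\deg(a\oplus Q).$$
Now choose $D\in\pi[a\cap X]$. Then $D\approx a\cap X$ by (3). Since $Q\le_r Y$,
$$\deg D\le\pi[a]\vee\pi(\mathbf x)\le\deg(a\oplus Y).$$
This contradicts the property of $a$ from Lemma 4.4. ∎

**Proof of Theorem A.** The jump ideals $I$ and $J$ contain generics over $P$ and $Q$, respectively. By Lemma 3.1(2), each $X\in\mathcal S_I$ is coded in $I_{\ge\mathbf p}$, and hence in $J_{\ge\mathbf q}$. By Lemma 3.1(1), $X\in\mathcal S_J$. By symmetry, $I=J$.

Closure under $*$ now lets us apply Proposition 5.1 at every degree, to both $\pi$ and $\pi^{-1}$. Thus
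$$\mathbf x\le\pi(\mathbf x)\le\pi^{-1}(\pi(\mathbf x))=\mathbf x.\qquad∎$$

## 6. Proof of Theorem C

Let $I$ be as in Theorem C. Call $Z$, and its degree, *small* if $Z^*\in\mathcal S_I$. In a jump ideal every degree is small. In $\mathcal D_h(\le\mathcal O)$, Spector's theorem shows that the small degrees are those other than the top. So smallness is definable.

If $Z_0$ and $Z_1$ are small, some $H\in\mathcal S_I$ is generic over each of them. Each $Z_i\oplus H$ is then small; for $r=h$ this follows from (G1).

### Coding relations

**Lemma 6.1.** *For each $k$ there is a formula $\psi_k$ with the following property. Let $Z$ be small, and let $(A_{n,1},\dots,A_{n,k})_{n\in\omega}$ be a sequence of tuples of sets $\le_r Z$ whose join lies in $\mathcal S_I$. Then $\psi_k$, with suitable parameters from $I$, defines the corresponding set of tuples of degrees.*

*Proof.* First consider an antichain $\{\mathbf a_n:n\in\omega\}$ given by such a sequence. We may take each $A_n$ introreducible.

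A *condition* is a triple $(\sigma_0,\sigma_1,l)$, where $\sigma_0,\sigma_1$ are strings of equal length and $l\in\omega$. An extension may lengthen the strings and increase $l$, but the two strings must agree at all new positions in
$$B_l=\{\langle n,m\rangle:n<l,\ m\in A_n\}.$$
Build a descending sequence of conditions with $l\to\infty$, whose unions $G_0,G_1$ are each generic over $Z$. For every $Y\le_r Z$ and every pair of Turing functionals $\Phi_0,\Phi_1$, include a condition that either makes $\Phi_0(Y\oplus\sigma_0)$ and $\Phi_1(Y\oplus\sigma_1)$ incompatible, or has no extension that does so. The construction is arithmetic in $Z^*\oplus\bigoplus_nA_n$, so $G_0,G_1\in\mathcal S_I$.

We claim that, for $\mathbf y\le\mathbf z$,
$$\exists n\,(\mathbf a_n\le\mathbf y)\iff\mathbf y\text{ is not the meet of }\mathbf y\vee\mathbf g_0\text{ and }\mathbf y\vee\mathbf g_1.\tag{4}$$

If $A_n\le_r Y$, then $\{m\in A_n:\langle n,m\rangle\in G_0\}$ is reducible to both sets $Y\oplus G_i$. By genericity it is not reducible to $Z$.

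Conversely, suppose $Y$ bounds no $A_n$, and let $W\le_r Y\oplus G_i$ for both $i$. By (G1), after replacing $Y$ by an equivalent set, we have $W=\Phi_i(Y\oplus G_i)$ for Turing functionals $\Phi_i$. Choose a condition $(\sigma_0,\sigma_1,l)$ in the sequence with no extension giving incompatible outputs. By 2-genericity, we may also assume that $\Phi_i(Y\oplus\cdot)$ is total a.e. in $[\sigma_i]$ for both $i$.

Every sensitive position for $\Phi_0$ lies in $B_l$. Otherwise, take $\sigma_0\mu$ and $\sigma_0\mu'$ that differ only at a position outside $B_l$ and give different outputs at some $m$. Choose $\xi$ so that $\Phi_1(Y\oplus\sigma_1\mu\xi)(m)$ converges. One of $(\sigma_0\mu\xi,\sigma_1\mu\xi,l)$ and $(\sigma_0\mu'\xi,\sigma_1\mu\xi,l)$ is then an extension with incompatible outputs.

If there were infinitely many sensitive positions, $Y$ would therefore compute an infinite subset of some $A_n$, and hence $A_n$ itself. So there are finitely many, and Lemma 2.1 gives $W\le_T Y$. This proves (4). The antichain is the set of minimal $\mathbf y\le\mathbf z$ satisfying the right side of (4).

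For a general relation, take $H\in\mathcal S_I$ generic over $Z$, with columns $H_n$. By (G3), the sets $\{\mathbf h_n:n\in\omega\}$ and $\{\mathbf a_{n,j}\vee\mathbf h_n:n\in\omega\}$, for $1\le j\le k$, are antichains below the small degree $\mathbf z\vee\mathbf h$. So they are uniformly definable from parameters. The unique member of the $j$th of the latter antichains above $\mathbf h_n$ is $\mathbf a_{n,j}\vee\mathbf h_n$. By (G2), its meet with $\mathbf z$ is $\mathbf a_{n,j}$. This defines the relation. ∎

### Interpreting numbers and sets

A *model* is a tuple of parameters that defines, through $\psi_1$ and $\psi_3$, a model of the finite theory $\mathsf{PA}^-$ whose domain has a small upper bound. This is a first-order condition. By Lemma 6.1, the columns of a generic carry a standard model.

A *link* is the composition of two relations defined by $\psi_2$. If $\mathbf z_0,\mathbf z_1$ are small, every nonempty finite relation between degrees below $\mathbf z_0$ and degrees below $\mathbf z_1$ is a link. To see this, choose $H\in\mathcal S_I$ generic over each $Z_i$, and route the $n$th pair through $\mathbf h_n$.

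It follows that a model $M$ is standard if and only if, for every model $M'$ and every $m\in M$, some link is a bijection from $[0,m]^M$ onto an interval $[0,m']^{M'}$. Elements of two standard models represent the same number exactly when such a bijection exists between their intervals. This interprets $(\omega,+,\times)$ without parameters.

Links also let us quantify over finite sequences of degrees with a small upper bound. So "$n\in\operatorname{Set}(\bar{\mathbf t})$" is definable for tuples in which $\mathbf f_0\vee\mathbf f_1$ is small. We represent sets by those tuples of this kind that code a set. By Lemma 3.1, the sets represented are exactly the members of $\mathcal S_I$. Thus $(I,\le)$ interprets $\mathcal M_I$ without parameters.

In the other direction, $\le_T$ and $\le_{\rm a}$ are definable in $\mathcal M_I$, the latter by quantifying over finite jump hierarchies. For $\mathcal D_h(\le\mathcal O)$, we use Kleene's theorem that the sets $\le_h Y$ form the least $\omega$-model of $\Delta^1_1$-comprehension containing $Y$. For $X,Y\in\mathcal S_I$, we have $X\le_h Y$ exactly when $X$ belongs to every such model that is coded in $\mathcal S_I$. Indeed, if $Y$ is small, the least model is coded in $\mathcal S_I$. If $Y$ is not small, both conditions hold for all $X\in\mathcal S_I$.

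It remains to define the degree of an interpreted set.

### The degree map for $\mathcal D_h(\le\mathcal O)$

We have $\deg X\le\mathbf y$ if and only if either $\mathbf y$ is the top, or $\mathbf y$ is the meet of two degrees that each bound a code for $X$. Sufficiency follows from Lemma 3.1(1). For necessity, let $Y$ be small and take $G_0\oplus G_1\in\mathcal S_I$ generic over $Y$. The degrees $\mathbf y\vee\mathbf g_i$ work by Lemma 3.1(2) and (G3). The degree of $X$ is the least such $\mathbf y$.

### The degree map for jump ideals

For $Z\in\mathcal S_I$, let $(Z_e)$ be the standard $Z^*$-computable list of the sets $\le_r Z$. It is uniformly definable in $\mathcal M_I$.

A *chart* consists of an interpreted set $Z$, a standard model, and a $\psi_2$-defined function $e\mapsto\mathbf y_e$ on that model, such that
$$\kappa(\deg Z_e)=\mathbf y_e$$
is a well-defined isomorphism from $[\mathbf 0,\deg Z]$ onto an ideal of $I$. Being a chart is a first-order condition. By Lemma 6.1, the identity map of every principal ideal of $I$ is given by a chart.

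In the next statement, capital letters range over interpreted sets and bold letters range independently over $I$. We claim that $\deg X=\mathbf y$ if and only if:

> For all $G,\mathbf s$ there are $B,\mathbf t$ such that, for all $W,\mathbf v$, some chart $\kappa$ satisfies $\kappa(\deg X)=\mathbf y$, $\kappa(\deg G)=\mathbf t$, $\kappa(\deg B)=\mathbf s$, $\deg W\in\operatorname{dom}\kappa$ and $\mathbf v\in\operatorname{ran}\kappa$.

If $\deg X=\mathbf y$, identity charts witness the statement.

Conversely, assume the statement. Choose $G\in\mathcal S_I$ generic over $\emptyset$, put $\mathbf s=\deg G$, and obtain $B,\mathbf t$. Take $C\in\mathcal S_I$ with degree above $\deg X$, $\mathbf y$, $\deg B$ and $\mathbf t$. Put $W=C^{*N}$ and $\mathbf v=\deg W$. Proposition 5.1, with $P=Q=\emptyset$ and $H=G$, applies to the resulting chart and to its inverse. Hence $\deg X\le\mathbf y\le\deg X$. This completes the proof of Theorem C. ∎

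**Scope.** Proposition 5.1 needs several jumps of room above the degrees involved. It therefore does not decide rigidity for $\mathcal D_T(\le\mathbf 0')$ or $\mathcal D_{\rm a}(\le\mathbf 0^{(\omega)})$.
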